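\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,mathrsfs}
\newcommand{\sx}{\mathscr{X}}
\newcommand{\sy}{\mathscr{Y}}
\newcommand{\sw}{\mathscr{W}}
\newcommand{\sco}{\mathscr{O}}
\newcommand{\scd}{\mathscr{D}}
\newcommand{\sca}{\mathscr{A}}
\newcommand{\srr}{\mathscr{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\tG}{\widetilde{\mathbf{G}}}
\newcommand{\Drig}{\mathbf{D}_{\mathrm{rig}}^{\dagger}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Ind}{\mathrm{Ind}}
\begin{document}

\title{Properness of eigenvarieties and crystalline periods of large slope}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

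\begin{abstract}
Hansen attached to a reductive group an eigenvariety whose weight map is locally finite in the domain. We prove that the weight map also satisfies the valuative criterion of properness in two settings of arbitrary rank: for $\mathrm{GL}_n$ over a CM field, on every component with generically irreducible Galois representation, and for unitary groups of any signature, on every component of full dimension. The CM field is assumed to contain an imaginary quadratic field in which $p$ splits. Nothing is assumed about weights, residual representations or classical points. For these spaces, this settles the higher rank form of a question of Coleman and Mazur. The main new tool is a gap principle for the slopes of crystalline periods in a family of $(\varphi,\Gamma)$-modules.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Eigenvarieties and properness}

The eigencurve and its higher-dimensional relatives are glued from pieces of bounded slope, each finite over a region of weight space. The gluing gives no control over what happens as the slope grows. Coleman and Mazur \cite{CM} asked whether a family of finite slope eigenforms over a punctured disc can converge, at the puncture, to a form of infinite slope. After partial results of Buzzard and Calegari \cite{BuC,Cal}, Diao and Liu \cite{DL} proved that it cannot, and Ye \cite{Ye} gave a second proof. Hilbert eigenvarieties have been treated by Hattori \cite{Hat} at certain integral weights, and recently by Zhu \cite{Zhu}. All of these results concern $\mathrm{GL}_2$. In this article we treat groups of arbitrary rank.

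Fix a prime $p$. Let $\G$ be the restriction of scalars to $\Q$ of a connected reductive group over a number field, split at the places above $p$, and let $K^p$ be a tame level. Building on work of Ash--Stevens and Urban, Hansen \cite[Theorem 1.1.2]{Han} constructed a rigid space $\sx=\sx_{\G,K^p}$ with a weight map $w:\sx\to\sw$. Its points over $\lambda$ are the finite-slope eigenpackets in the overconvergent cohomology $H^*(Y(K^pI),\scd_\lambda)$. Part i of his theorem says that $w$ has discrete fibers and is locally finite in the domain. We strengthen this local statement to a global one. Write $\B$ for the closed unit disc over a finite extension of $\Q_p$, and $\B^*=\B\smallsetminus\{0\}$.

\textbf{Definition 1.1.1.} \emph{A closed subspace $\sy\subset\sx$ is} proper \emph{if every morphism $\B^*\to\sy$ extends to $\B$.}

A morphism $\B^*\to\sw$ always extends, so this is the valuative criterion for $w$ used in \cite{BuC,DL}. It is not properness in Kiehl's sense, since $w$ may have infinite fibers.

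Our unconditional results use the following hypothesis.

\textbf{(CM)} \emph{$F$ is a CM field containing an imaginary quadratic field in which $p$ splits.}

We write $F^+$ for the maximal totally real subfield. When $\G=\mathrm{Res}_{F/\Q}\mathrm{GL}_n$, each point $x\in\sx$ has an associated semisimple representation $\rho_x:G_F\to\mathrm{GL}_n(\overline{\Q}_p)$ by \cite{Sch,JN}.

\textbf{Theorem 1.1.2.} \emph{Assume} (CM), \emph{and let $\G=\mathrm{Res}_{F/\Q}\mathrm{GL}_n$ with $n\geq2$. For any tame level, the union of the irreducible components of $\sx$ which contain a point $x$ with $\rho_x$ irreducible is proper.}

These components need not contain any classical point. Following \cite{Han}, the \emph{core} $\sx^\circ$ is the union of the components of $\sx^{\mathrm{red}}$ of dimension $\dim\sw$.

\textbf{Theorem 1.1.3.} \emph{Assume} (CM), \emph{and let $\G$ be the restriction of scalars of the unitary group of a Hermitian space over $F$, of any dimension and signature. For any tame level, $\sx^\circ$ is proper. In particular, if $\G(\mathbf{R})$ is compact then $\sx$ is proper.}

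The next consequence was proved for the eigencurve by Hattori and Newton \cite{HN}.

\textbf{Corollary 1.1.4.} \emph{In Theorem 1.1.3, an irreducible component of $\sx^\circ$ with finite fibers over $\sw$ is finite over $\sw$, and maps onto a connected component of $\sw$.}

\subsection{The connection with Galois representations}

Let $K/\Q_p$ be finite. We call a character $\eta:K^\times\to\overline{\Q}_p^\times$ a \emph{period} of a representation $\rho$ of $G_K$ if there is a nonzero map of $(\varphi,\Gamma_K)$-modules $\srr_K(\eta)\to\Drig(\rho)$. A period of a pseudocharacter means a period of the corresponding semisimple representation. Both theorems above rest on a local result.

\textbf{Theorem 1.2.1.} \emph{Let $\Theta:G_K\to\sco(\B^*)$ be a continuous pseudocharacter and $\eta:K^\times\to\sco(\B^*)^\times$ a continuous character. If $\eta_z$ is a period of $\Theta_z$ for a Zariski-dense set of $z$, then $\eta$ takes values in $\sco(\B)^\times$.}

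There is no condition on the dimension or on the Sen weights. The method of Diao and Liu is to extend a de Rham period across the puncture and compare it with the crystalline one. In higher rank, several Sen weights may be constant integers along the disc. The de Rham periods then need not single out the crystalline line, which could a priori have an essential singularity. We therefore do not try to extend the period. Instead we show that nearby fibers cannot carry periods of many different large slopes.

\textbf{Theorem 1.2.2 (Gap principle).} \emph{Let $D$ be a $(\varphi,\Gamma_{\Q_p})$-module of rank $n$ over $\B$, let $q=p^f$, and let $R\geq2q$. There is a constant $C$ with the following property. Suppose $z_0,\dots,z_n\in\B$ and $a_0,\dots,a_n\in\overline{\Q}_p^\times$ satisfy $D_{z_i}^{\Gamma=1,\,\varphi^f=a_i}\neq0$, and that the slopes $h_i=v_p(a_i)$ satisfy $h_0\geq C$ and $2q\leq h_{i+1}/h_i\leq R$. Then}
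\[
\min_i v_p(z_i)\leq C\log h_0.
\]

The logarithm is optimal (Remark 3.2.1). A hole in an eigenvariety would give slopes growing only linearly in $v_p(z)$.

The idea of the proof is as follows. On a fixed annulus, a period of slope $h$ has a dominant Laurent exponent of size comparable to $h$. The $n+1$ periods almost solve a single differential system of rank $n$, so their Wronskian is very small. On the other hand, functions with well separated dominant exponents have a large Wronskian. The argument is in the spirit of the Wronskian estimates of Dwork--Robba \cite{DR} and of the exponents of Christol--Mebkhout \cite{ChM}, although we use neither.

Hansen conjectured that all points of his eigenvarieties for $\mathrm{GL}_n$ have Galois representations with prescribed crystalline periods. Theorem 1.2.1 gives the following.

\textbf{Theorem 1.2.3.} \emph{Let $F$ be any number field and $\G=\mathrm{Res}_{F/\Q}\mathrm{GL}_n$. Parts i and iii of} \cite[Conjecture 1.2.2]{Han} \emph{imply that all of $\sx$ is proper.}

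To prove Theorem 1.1.2 we have to produce periods without classical points. We do this by placing a twist of $x$ on the core of an eigenvariety for $U(n,n)$. This strategy is due to McDonald \cite{McD}, who adapted the degree shifting of \cite{ACC} to the eigenvarieties of completed cohomology, at non-Eisenstein and decomposed generic maximal ideals. In \S5 we carry it out for overconvergent cohomology. A theorem of A'Campo, Hevesi, Thorne and Whitmore \cite{AHTW} takes the place of the residual hypotheses.

One would like to know that all of $\sx$ is proper for every $\G$. We do not prove this. Our method needs Galois representations, and even under (CM) it leaves open the generically reducible components for $\mathrm{GL}_n$.

\subsection{Notation and terminology}

We follow \cite{Han}. Thus $B=TN$ is a Borel subgroup at $p$, $I$ is the Iwahori subgroup, and $\sca_\lambda=\varinjlim\mathbf{A}^s_\lambda$ is the module of locally analytic functions with dual $\scd_\lambda$. A choice of uniformizers gives a lattice $\Lambda'\subset T(\Q_p)$ complementary to $T(\Z_p)$. The operators $U_t$ are indexed by a monoid $\Lambda$ generating $\Lambda'$, and $\phi$ is the map from the Hecke algebra to $\sco(\sx)$. A subscript $x$ on a Hecke module denotes localization at $x$.

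The letter $L$ denotes a large enough finite extension of $\Q_p$. Uniformizers correspond to geometric Frobenius elements, and $\epsilon$ is the cyclotomic character, of Hodge--Tate weight $-1$. Under (CM), $\Sigma$ is the set of places of $F$ above a fixed $p$-adic place of the imaginary quadratic subfield. We use $\Sigma$ to identify the $\Q_p$-points of a unitary group with $\prod_{v\in\Sigma}\mathrm{GL}_m(F_v)$.

\section{Background}

\subsection{Eigenvarieties and parameters}

Fix a controlling operator $U_t$. By \cite[\S\S4.2--4.3]{Han}, the map $(w,\phi(U_t)^{-1})$ is a finite morphism from $\sx$ to a Fredholm hypersurface in $\sw\times\mathbf{A}^1$, and the Hecke operators generate $\sco_\sx$ over it. Integral Hecke operators are bounded by $1$ on $\sx$. Consequently, let $\sy\subset\sx$ be reduced and closed, and suppose a Zariski-dense set of its points have Galois representations unramified outside a fixed finite set. Then their traces interpolate to a continuous pseudocharacter on $\sy$ (\cite[Proposition 7.1.1]{Che}, \cite[Lemma 7.2.11]{BC}).

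For $x$ of weight $\lambda$, let $\xi_x$ be the character of $T(\Q_p)$ which equals $\lambda^{-1}$ on $T(\Z_p)$ and sends $t\in\Lambda$ to $\phi_x(U_t)$. On a factor $\mathrm{GL}_m(F_v)$ put
\[
\delta_{v,j}=\xi_{v,m+1-j}\,\epsilon^{1-j}\qquad(1\leq j\leq m).
\]
We call $\delta=(\delta_{v,j})$ the \emph{parameter} of $x$. These characters vary analytically on $\sx$.

\textbf{Lemma 2.1.1.} \emph{Let $\sw'=\sw$ if $\G$ is unitary. If $\G=\mathrm{Res}_{F/\Q}\mathrm{GL}_n$, let $\sw'\subset\sw$ be the weights with a given finite order restriction to the center. Let $Z$ be an irreducible component of $w^{-1}(\sw')$ of dimension $\dim\sw'$. There is an affinoid open $V\subset Z$ such that, for every $c$, the following points are Zariski-dense in $Z$: those points of $V$ with arithmetic weight whose algebraic part pairs to more than $c$ with all positive coroots. One may also require the algebraic part to avoid a given hyperplane not containing all such weights. For large $c$ these points are classical.}

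\emph{Proof.} This is standard. The component $Z$ maps finitely onto a component of a Fredholm hypersurface over $\sw'$. By \cite[Propositions 4.1.2--4.1.3]{Han}, $w(Z)$ is Zariski-open in $\sw'$, so it contains an arithmetic weight. Choose $V$ finite and surjective over a ball around this weight. The weights described are Zariski-dense in the ball. Slopes are bounded on $V$, so the control theorem \cite[Theorem 3.2.5]{Han} applies for large $c$. $\square$

\subsection{Galois representations}

Assume (CM). Let $S$ be a finite set of primes containing $p$ and those at which $F$ or the level is ramified. We use three known results.

\textbf{(G1)} Let $\G$ come from $\mathrm{GL}_m/F$ or from a unitary group in $m$ variables. Let $\pi$ be an irreducible subquotient of $\varinjlim_KH^*(Y(K),\mathscr{L}_\lambda)$, for $\lambda$ dominant algebraic. Then $\pi$ has an associated semisimple representation $\rho:G_F\to\mathrm{GL}_m(\overline{\Q}_p)$. At $v\in\Sigma$ it is de Rham with $\tau$-Hodge--Tate weights $\lambda_{\tau,i}+m-i$, and
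\[
\mathrm{WD}(\rho|G_{F_v})^{\mathrm{ss}}\simeq\mathrm{rec}(\pi_v\otimes|\det|^{(1-m)/2})^{\mathrm{ss}}.
\]
For cusp forms on $\mathrm{GL}_m$ this is the main theorem of \cite{AHTW}. Shin's base change \cite{Shi} gives it for cusp forms on unitary groups. Franke's theorem \cite{Fra} reduces the general case to cusp forms on Levi subgroups. In particular, for $\mathrm{GL}_m$, irreducibility of $\rho$ forces $\pi$ to be cuspidal.

\textbf{(G2)} Consider $\mathrm{GL}_m/F$ or the quasi-split group $U(m,m)$. Let $\mathbb{T}$ be the image of the integral spherical Hecke algebra outside $S$ acting on the $\Z/p^r$-cohomology of a locally symmetric space of neat level. Modulo a nilpotent ideal, whose exponent is independent of $r$ and of the level, $\mathbb{T}$ carries a continuous determinant of $G_{F,S}$ with the Hecke polynomials as characteristic polynomials of Frobenius (\cite[Chapter V]{Sch}, \cite[\S5]{NT}).

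Call an eigenpacket \emph{approximable} if, for each $r$, it maps the common annihilator of some finite collection of these torsion cohomology groups into $p^r\overline{\Z}_p$. By (G2), an approximable eigenpacket has a Galois representation.

\textbf{(G3)} For $\mathrm{GL}_n/F$, the space $\sx^{\mathrm{red}}$ carries a continuous $n$-dimensional pseudocharacter of $G_F$ associated with $\phi$ \cite[Theorem B]{JN}. Its absolutely irreducible locus is Zariski-open.

\subsection{Periods in families}

Our reference for $(\varphi,\Gamma)$-modules over rigid spaces is \cite{KPX}. The functor $\Drig$ is exact and commutes with base change. In particular a period of $\rho$ is a period of $\rho^{\mathrm{ss}}$.

Let $\Theta$ be a continuous pseudocharacter on a reduced affinoid $V$. By \cite[Lemma 7.8.11]{BC}, there are a normal finite cover of $V$ and a blow-up $V'$ of that cover on which $\Theta$ is the trace of a continuous representation on a vector bundle. The fibers of this representation are semisimple on a dense Zariski-open subset.

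\textbf{Lemma 2.3.1.} \emph{Let $\Theta$ be a continuous pseudocharacter of $G_K$ and $\eta$ a continuous character of $K^\times$, both over a reduced rigid space. The set of points $y$ at which $\eta_y$ is a period of $\Theta_y$ is Zariski-closed.}

\emph{Proof.} We may work on an affinoid $V$. Let $\rho$ be the representation on $V'$. The sheaf $H^2_{\varphi,\Gamma}(\Drig(\rho)^\vee(\eta\epsilon))$ is coherent and commutes with base change \cite[\S4.4]{KPX}. By Tate duality, its support is the set where $\eta_y$ is a period of $\rho_y$. The image of the support in $V$ is closed. It is contained in the set in question, and agrees with it over a dense Zariski-open subset. Conclude by Noetherian induction. $\square$

\section{Crystalline periods of large slope}

\subsection{Wronskians on an annulus}

Let $\cI\subset(0,\infty)$ be a bounded open interval. Let $f=\sum c_jT^j\neq0$ be a Laurent series over a finite extension of $\Q_p$, convergent for $v_p(T)\in\cI$. Put
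\[
v_s(f)=\min_j\,(v_p(c_j)+js).
\]
For fixed $s$ this is a valuation. For fixed $f$ it is concave and piecewise affine in $s$. When $s$ is irrational, the minimum is attained at a unique index $j_s(f)$, which is the derivative of $v_s(f)$. For a vector of series, $v_s$ denotes the minimum over the coordinates and $j_s$ its derivative.

Let $\theta=T\,d/dT$ and $W(f_0,\dots,f_m)=\det(\theta^kf_i)_{0\leq k,i\leq m}$.

\textbf{Proposition 3.1.1.} \emph{Fix $m\geq0$, $R\geq1$ and a compact interval $\cI'\subset\cI$. There is a constant $C$, independent of the coefficient field, with the following property. Suppose $H\geq C$ and}
\[
|j_s(f_i)|\leq RH\quad(0\leq i\leq m),\qquad j_s(f_{i+1})-j_s(f_i)\geq H\quad(0\leq i<m)
\]
\emph{for all irrational $s\in\cI$. Put $\sigma(s)=\sum_iv_s(f_i)$. Then for all $s\in\cI'$,}
\[
\sigma(s)\leq v_s(W(f_0,\dots,f_m))\leq\sigma(s)+C\log H.
\]

\emph{Proof.} The first inequality holds on all of $\cI$, because $v_s(\theta f)\geq v_s(f)$. We prove the second by induction on $m$, for all $\cI'$ at once. The case $m=0$ is trivial. For $m\geq1$ put $W=W(f_0,\dots,f_m)$ and
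\[
g_0=W(f_0,\dots,f_{m-2}),\quad g_1=W(f_0,\dots,f_{m-2},f_{m-1}),\quad g_2=W(f_0,\dots,f_{m-2},f_m),
\]
with $g_0=1$ if $m=1$. Jacobi's identity reads $g_0W=W(g_1,g_2)$.

Choose compact intervals $\cI'\subset\cI_1\subset\cI_2\subset\cI$, each in the interior of the next. By induction, on $\cI_2$ each $v_s(g_k)$ is within $O(\log H)$ of the sum of the $v_s(f_i)$ involved. This has two consequences.

First, $v_s(g_k)$ is concave and within $O(\log H)$ of an $O(H)$-Lipschitz function. Hence $j_s(g_k)=O(H)$ on $\cI_1$.

Second, $v_s(g_2)-v_s(g_1)=v_s(f_m)-v_s(f_{m-1})+O(\log H)$, and the main term has derivative at least $H$. Let $\varepsilon=C'(\log H)/H$ with $C'$ a large constant. Then $v_s(g_2)-v_s(g_1)$ is nonconstant on every subinterval of $\cI_1$ of length $\varepsilon$. Each such subinterval therefore contains an irrational $s$ with
\[
j:=j_s(g_2)-j_s(g_1)\neq0.
\]
Call such an $s$ \emph{good}.

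On a thin annulus around a good $s$ we have $g_2/g_1=cT^j(1+g)$ with $v_s(g)>0$. Thus
\[
\frac{W(g_1,g_2)}{g_1g_2}=j+\theta\log(1+g).
\]
The constant Laurent coefficient of the right side is $j$. So its valuation is at most $v_p(j)\leq\log_p|j|=O(\log H)$. It follows that at good points
\[
v_s(W)\leq v_s(g_1)+v_s(g_2)-v_s(g_0)+O(\log H)=\sigma(s)+O(\log H).
\]

Now let $s\in\cI'$ be arbitrary. For large $H$ there is a good $s'$ with $|s-s'|\leq\varepsilon$, and $s''=2s'-s$ lies in $\cI$. Using concavity, the upper bound at $s'$ and the lower bound at $s''$, we get
\[
v_s(W)\leq2v_{s'}(W)-v_{s''}(W)\leq2\sigma(s')-\sigma(s'')+O(\log H)=\sigma(s)+O(H\varepsilon+\log H).
\]
Since $H\varepsilon=O(\log H)$, we are done. $\square$

\subsection{The gap principle}

\emph{Proof of Theorem 1.2.2.} The module $D$ is defined over the product of $\B$ with an annulus $0<v_p(T)\leq r_0$, where we may take $r_0<1/(p-1)$. Put $r=r_0/2q$. The fiber $D_0$ is free over the closed annulus $r/q\leq v_p(T)\leq2qr$, whose ring of functions is a principal ideal domain. Lift a basis. The locus where the lift is not a basis is Zariski-closed and misses $z=0$, so $|z|$ is bounded below on it. After shrinking $\B$, which is harmless for the theorem, we have a basis of $D$ over this closed annulus. We write elements as column vectors.

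\emph{Step One: the dominant exponent of a period.} Let $0\neq e\in D_z$ satisfy $\varphi^fe=ae$, and put $h=v_p(a)$. If $e$ converges for $0<v_p(T)\leq s$ with $qs\leq r_0$, then $e=\psi^f(ae)$ converges for $0<v_p(T)\leq qs$. Here $\psi$ is the usual left inverse of $\varphi$. So $e$ converges up to $r_0$, whatever $z$ is.

The matrix of $\varphi^f$ is invertible over the product of $\B$ with $r/q\leq v_p(T)\leq2r$. Moreover $v_s(\varphi^fg)=v_{qs}(g)$ for a function $g$. Hence there is a constant $C_1$, depending only on $D$ and $q$, with
\[
|v_{qs}(e)-v_s(e)-h|\leq C_1\qquad(r/q\leq s\leq2r).
\]
For irrational $s\in[r,2r]$, compare the derivative of the concave function $v_s(e)$ with its chords over $[s,qs]$ and $[s/q,s]$. This gives
\begin{equation}\label{freq}
\frac{h-C_1}{(q-1)s}\leq j_s(e)\leq\frac{q(h+C_1)}{(q-1)s}.
\end{equation}
In particular $h\geq-(q+1)C_1/(q-1)$, so slopes are bounded below near $z=0$.

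\emph{Step Two: the Wronskian is large.} Choose nonzero $e_i\in D_{z_i}^{\Gamma=1,\varphi^f=a_i}$, all defined over one finite extension $L'$. Let $\omega$ be a row vector whose entries form an integral basis of the unramified extension of $L'$ of degree $n$. The functions $f_i=\omega e_i$ satisfy $v_s(f_i)=v_s(e_i)$ for all $s$.

Put $H=h_0/2r$ and suppose $h_0\geq(q+1)C_1$. On $[r,2r]$, (\ref{freq}) gives
\[
j_s(f_{i+1})-j_s(f_i)\geq\frac{qh_i-(q+1)C_1}{(q-1)s}\geq H,\qquad j_s(f_i)=O(H).
\]
Fix a compact interval $\cI'\subset(r,2r)$ with distinct rational endpoints, such that $\log(1+T)$ has no zero with $v_p(T)\in\cI'$. For large $h_0$ and $s\in\cI'$, Proposition 3.1.1 gives
\begin{equation}\label{large}
v_s(W(f_0,\dots,f_n))\leq\sum_iv_s(e_i)+O(\log h_0).
\end{equation}

\emph{Step Three: the Wronskian is small.} The Lie algebra of $\Gamma$ acts on $D$ by an $\sco(\B)$-linear connection over the derivation $(1+T)\log(1+T)\,d/dT$ (\cite[\S4.1]{Ber}, \cite[\S2.2]{KPX}). Over $\cI'$, a $\Gamma$-invariant $e\in D_z$ therefore satisfies $\theta e=A(z)e$. The matrix $A$ is analytic on the product of $\B$ with the annulus of $\cI'$. Hence $\theta^ke=A_k(z)e$, where $A_0=1$ and $A_{k+1}=\theta A_k+A_kA$.

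Put $u=\min_iv_p(z_i)$ and write
\[
\theta^kf_i=\omega A_k(0)e_i+\omega\bigl(A_k(z_i)-A_k(0)\bigr)e_i.
\]
The first term has valuation at least $v_s(e_i)-O(1)$. The second has valuation at least $v_s(e_i)+u-O(1)$. The matrix of first terms has determinant zero, since $e_0,\dots,e_n$ are $n+1$ vectors with $n$ coordinates. Expanding the Wronskian by columns gives
\[
v_s(W(f_0,\dots,f_n))\geq\sum_iv_s(e_i)+u-O(1).
\]
Comparison with (\ref{large}) gives $u=O(\log h_0)$. $\square$

\textbf{Remark 3.2.1.} The logarithm cannot be improved, even in rank one. Let $D$ have a basis fixed by $\varphi$ on which $\Gamma$ acts by $\langle\epsilon\rangle^{-z}$, where $\langle\cdot\rangle$ is the projection to $1+2p\Z_p$. If $z=k$ is a positive multiple of $2(p-1)$, then $\log(1+T)^k$ is a $\Gamma$-invariant of slope $k$. Take $z_i=h_i=2(p-1)(2p)^ip^u$.

\subsection{Periods on a punctured disc}

A bounded function on $\B^*$ extends to $\B$, with the same supremum norm as on the circle $|z|=1$. So a continuous character or pseudocharacter of a compact group over $\B^*$ extends continuously to $\B$. A unit on $\B^*$ has the same dominant monomial at all radii, so it is a power of $z$ times a unit on $\B$.

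\emph{Proof of Theorem 1.2.1.} By Lemma 2.3.1, $\eta_z$ is a period of $\Theta_z$ for every $z\neq0$. Both $\Theta$ and $\eta|\mathcal{O}_K^\times$ extend to $\B$. After twisting both by a character of $G_K$ over $\B$, we may assume $\eta$ is unramified. Its value $a$ on a uniformizer is $z^m$ times a unit on $\B$. Suppose $m\neq0$.

The space $V'$ of \S2.3 for $V=\B$ is a smooth curve, finite over $\B$. Replace $\B$ by a small disc in $V'$ around a point above $0$. This multiplies $m$ by a positive integer. Now $\Theta$ is the trace of a representation $\rho$ over $\sco(\B)$, and $\rho_z$ is semisimple for $z\neq0$.

Let $f$ be the residue degree of $K$ and $q=p^f$. The module $\srr_K(\eta_z)$ has a $\Gamma_K$-invariant generator on which $\varphi^f$ acts by $a(z)$ \cite[\S6.2]{KPX}. Put $D=\Drig(\Ind_{G_K}^{G_{\Q_p}}\rho)$. This is induced from $\Drig(\rho)$ along $\Gamma_K\subset\Gamma$, so
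\[
D_z^{\Gamma=1,\,\varphi^f=a(z)}\neq0\qquad\text{for all }z\neq0.
\]
The slope of $a(z)$ is $mv_p(z)$ plus a constant. By Step One above, $m$ cannot be negative. If $m>0$, apply Theorem 1.2.2 to $z_i=p^{(3q)^iu}$ with $R=4q$. We get $u\leq C\log(mu+O(1))$ for all large integers $u$, which is absurd. $\square$

\section{Properness}

\subsection{A criterion}

Let $\G$ be any group as in \S1.1, and let $\sy\subset\sx$ be reduced and closed. A continuous character $\eta:K^\times\to\sco(\sy)^\times$ is a \emph{period on $\sy$} if there is a continuous pseudocharacter $\Theta:G_K\to\sco(\sy)$ such that $\eta_y$ is a period of $\Theta_y$ for a Zariski-dense set of $y$.

\textbf{Proposition 4.1.1.} \emph{Suppose that, for a controlling operator $U_t$, the function $\phi(U_t)$ lies in the group generated by constants and by the values of periods on $\sy$. Then $\sy$ is proper.}

\emph{Proof.} Let $g:\B^*\to\sy$ be a morphism. By Lemma 2.3.1 and Theorem 1.2.1, $g^*\phi(U_t)$ extends to a unit on $\B$. The weight and all Hecke operators are bounded on $\B^*$, so they extend too. We obtain a morphism $\B\to\sw\times\mathbf{A}^1$, which factors through the Fredholm hypersurface.

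A small disc $\B'$ around $0$ maps into an affinoid open $\Omega$ of the hypersurface. The preimage of $\Omega$ in $\sy$ is an affinoid, whose algebra is generated by $\sco(\Omega)$ and the Hecke operators. So $g^*$ maps this algebra into $\sco(\B')$. This defines the extension near $0$. $\square$

\emph{Proof of Theorem 1.2.3.} Part i of the conjecture attaches a representation $\rho_x$ to each point. By \S2.1 we get a pseudocharacter on $\sx^{\mathrm{red}}$. Part iii says that $\mathbf{D}^+_{\mathrm{crys}}(\wedge^i\rho_x\otimes\kappa_x)$ has $\phi_x(U_{v,i})$ as an eigenvalue of $\varphi^{f_v}$, for a character $\kappa_x$ of $G_{F_v}$ depending analytically on the weight. Since $\mathbf{D}^+_{\mathrm{crys}}=(\Drig)^{\Gamma}$ \cite[\S3]{Ber}, the unramified character with value $\phi(U_{v,i})$ on uniformizers is a period on $\sx^{\mathrm{red}}$. The product of the $U_{v,i}$ is a controlling operator. $\square$

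\subsection{Unitary groups}

Let $\G$ be as in Theorem 1.1.3, in $m$ variables.

\textbf{Proposition 4.2.1.} \emph{The core carries a continuous pseudocharacter of $G_F$ associated with $\phi$. For every $y\in\sx^\circ$, $v\in\Sigma$ and $i\leq m$, the character $\delta_{v,1}\cdots\delta_{v,i}$ of $y$ is a period of $(\wedge^i\rho_y|G_{F_v})^{\mathrm{ss}}$.}

\emph{Proof.} This is the usual interpolation of refinements, as in \cite{BC,KPX}. The pseudocharacter exists by Lemma 2.1.1 and (G1). By Lemma 2.3.1 it suffices to treat the points of Lemma 2.1.1, for large $c$.

At such a point $\delta_{v,j}=\chi_j\prod_\tau\tau^{-k_{\tau,j}}$, where $k_{\tau,1}<\dots<k_{\tau,m}$ are the Hodge--Tate weights and $\chi_j$ is smooth. The finite slope part of $\pi_v$ is its Jacquet module, so (G1) gives $\mathrm{WD}(\rho_y|G_{F_v})^{\mathrm{ss}}=\bigoplus\chi_j$.

The valuations of the $\delta_{v,j}(\varpi_v)$ are bounded on $V$. So the valuations of the $\chi_j(\varpi_v)$ are far apart when $c$ is large, and the monodromy operator vanishes. By \cite{Ber2}, the line $\chi_1\cdots\chi_i$ gives a submodule
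\[
\srr_{F_v}\Bigl(\chi_1\cdots\chi_i\prod_\tau\tau^{-k'_\tau}\Bigr)\subset\Drig(\wedge^i\rho_y|G_{F_v}),
\]
where $k'_\tau$ is a Hodge--Tate weight of $\wedge^i\rho_y$. Since $k'_\tau\geq k_{\tau,1}+\dots+k_{\tau,i}$, this submodule contains a copy of $\srr_{F_v}(\delta_{v,1}\cdots\delta_{v,i})$. $\square$

\emph{Proof of Theorem 1.1.3.} Up to a constant, $\phi(U_t)=\xi(t)$ is a Laurent monomial in values of the characters $\delta_{v,1}\cdots\delta_{v,i}$. Apply Propositions 4.1.1 and 4.2.1. If $\G(\mathbf{R})$ is compact, the bounded slope parts of cohomology are projective over weight space, so $\sx^\circ=\sx^{\mathrm{red}}$. $\square$

\emph{Proof of Corollary 1.1.4.} The component $Z$ maps finitely onto the zero locus of a Fredholm series $P$ over a connected component of $\sw$. There is a weight at which no nonzero coefficient of $P$ vanishes. Its fiber is finite, so $P$ is a polynomial. It suffices to show that the leading coefficient is a unit.

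If it is not, choose a disc $\B\to\sw$ on which it vanishes exactly at $0$. Let $Z'$ be the normalization of the one-dimensional part of $Z\times_\sw\B^*$. It is finite flat over $\B^*$. Some Hecke operator separates the points of a general fiber. Its characteristic polynomial has bounded coefficients, so is defined over $\sco(\B)$, and has nonzero discriminant.

By Puiseux's theorem, after shrinking $\B$ and making a finite base change, $Z'$ is a disjoint union of copies of $\B^*$. By Theorem 1.1.3, $\phi(U_t)$ extends to a unit on each copy. Up to sign, the leading coefficient of $P$ is a product of these functions. This is a contradiction. $\square$

\section{General linear groups}

Assume (CM), and let $\G=\mathrm{Res}_{F/\Q}\mathrm{GL}_n$ with $n\geq2$. Put $b=[F^+:\Q]$ and $d=n^2b$. Let $\tG$ be the restriction of scalars of the quasi-split unitary group in $2n$ variables. Its locally symmetric space $\widetilde Y$ has real dimension $2d$. Let $\bP=\G\mathbf{U}$ be the Siegel parabolic, with $\G$ embedded through the lower right block as in \cite[\S2.2]{ACC}. The two groups share the diagonal torus $T$ at $p$.

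The Satake map sends an eigenpacket for $\G$ with Galois representation $\rho$ to an eigenpacket for $\tG$ with Galois representation
\[
\rho\oplus\rho^*,\qquad\rho^*=\rho^{c,\vee}\epsilon^{1-2n}.
\]
Take $\widetilde K^p$ to be a neat principal congruence subgroup whose intersection with $\G$ lies in $K^p$. We use only the spherical Hecke operators outside $S$.

A \emph{shuffle} is a collection $J=(J_v)_{v\in\Sigma}$ of $n$-element subsets of $\{1,\dots,2n\}$. Put
\[
\ell(J)=\sum_{v\in\Sigma}[F_v:\Q_p]\cdot\#\{(i,j):i\in J_v,\ j\notin J_v,\ i>j\}.
\]
Every multiple of $b$ in $[0,d]$ is a value of $\ell$. The complementary shuffle $J^c$ has $\ell(J^c)=d-\ell(J)$.

For a parameter $\delta$ of $\G$, define a parameter $\delta_J$ of $\tG$ as follows. At $v$, put $\delta_{v,1},\dots,\delta_{v,n}$ in the positions $J_v$, and put $\delta_{v^c,n}^{-1}\epsilon^{1-2n},\dots,\delta_{v^c,1}^{-1}\epsilon^{1-2n}$ in the others. The map $\delta\mapsto\delta_J$ is a bijection, and we write $\tilde\delta\mapsto\tilde\delta^J$ for its inverse. For a point $x=(\rho,\delta)$, let $x_J$ be the eigenpacket $(\rho\oplus\rho^*,\delta_J)$ of $\tG$.

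\subsection{Homology and principal series}

In this subsection $\mathbf{H}$ is $\G$ or $\tG$, with a neat tame level $K'$, and $\bP'\subseteq\mathbf{H}$ is a rational parabolic subgroup, possibly $\mathbf{H}$ itself. Put $\cS=\Z_p[\mathbf{H}(\mathbf{A}_f^p)/K']$. For an $I$-module $V$, put
\[
H_*(\bP',V)=H_*\bigl(\bP'(\Q),\cS\otimes\mathrm{ind}_I^{\mathbf{H}(\Q_p)}V\bigr),
\]
where $\mathrm{ind}$ is compact induction.

For $\tG$, this is the homology of $\widetilde Y$ or of the union of its Borel--Serre faces of type $\bP'$. For $\bP'=\G$, it is the homology of the space $X$ obtained by dividing only by the $\Q$-split part of the center at infinity. The space $X$ has dimension $d-1$, and is a bundle of $(b-1)$-dimensional real tori over Hansen's space $Y$.

Let $\xi$ be a character of $T(\Q_p)$, with weight $\lambda$ and parameter $\delta$. Let $\cH_i(\bP',\delta)$ be the localization of $H_i(\bP',\sca_\lambda)$ at the ideal $\mathfrak{a}=(U_t-\xi(t))_{t\in\Lambda}$. By the slope decompositions of \cite[\S3.1]{Han}, it is finite-dimensional and dual to the corresponding part of cohomology with coefficients in $\scd_\lambda$.

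Let $r$ be the rank of $\Lambda'$. Let $\widehat\xi$ be the injective hull of $L[\Lambda']/\mathfrak{a}$, with $T(\Z_p)$ acting by $\lambda^{-1}$. It is an increasing union of finite successive extensions of $\xi$. Let $\Pi(\delta)=\Ind_{B(\Q_p)}^{\mathbf{H}(\Q_p)}\widehat\xi$ be the union of their locally analytic inductions, with the convention $f(gb)=b^{-1}f(g)$. The next lemma is a variant of results of Kohlhaase--Schraen \cite{KS} and Tarrach \cite{Tar}.

\textbf{Lemma 5.1.1.} \emph{There is a Hecke-equivariant isomorphism $\cH_i(\bP',\delta)\simeq H_{i+r}(\bP'(\Q),\cS\otimes\Pi(\delta))$.}

\emph{Proof.} Write $N=N(\Q_p)$ and $N_0=N(\Z_p)$. The module $\mathrm{ind}\,\sca_\lambda$ consists of the compactly supported locally analytic functions on $\mathbf{H}(\Q_p)/N_0$ with right $T(\Z_p)$-character $\lambda$. On it,
\[
(U_tf)(g)=\sum_{u\in tN_0t^{-1}/N_0}f(gt^{-1}u).
\]
Let $\mathcal{C}$ be the analogous space of functions on $\mathbf{H}(\Q_p)/N$. Summation over $N/N_0$ is a surjection $\mathrm{ind}\,\sca_\lambda\to\mathcal{C}$, which turns $U_t$ into right translation by $t^{-1}$. For controlling $t$ the groups $t^kN_0t^{-k}$ exhaust $N$. By compactness of supports, each element of the kernel is killed by a power of $U_t$. Hence $\mathcal{C}=\mathrm{ind}\,\sca_\lambda\otimes_{L[\Lambda]}L[\Lambda']$.

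The module $\mathcal{C}$ is free over $L[\Lambda']$, and $\mathcal{C}\otimes_{L[\Lambda']}\widehat\xi=\Pi(\delta)$. If $M_{\mathfrak{a}}$ is finite-dimensional, then $\mathrm{Tor}_j(M,\widehat\xi)=H^{r-j}_{\mathfrak{a}}(M)$ is $M_{\mathfrak{a}}$ for $j=r$ and zero otherwise. The universal coefficients spectral sequence gives the lemma. $\square$

Let $\mathbf{N}$ be the unipotent radical of $\bP'$, and let $\cS_{\mathbf{N}}$ be the $\mathbf{N}(\mathbf{A}_f^p)$-coinvariants of $\cS$. This is a finite direct sum of modules of the same type as $\cS$ for the Levi quotient. The spherical Hecke algebra of $\mathbf{H}$ acts on it through the Satake map.

Let $V$ be a $\bP'(\Q_p)$-module on which the compact open subgroups $N_0\subset\mathbf{N}(\Q_p)$ act compatibly through their Iwasawa algebras. Put $H_*(\mathbf{N}_p,V)=\varinjlim_{N_0}\mathrm{Tor}_*^{\Z_p[[N_0]]}(\Z_p,V)$.

\textbf{Lemma 5.1.2.} \emph{There is a natural isomorphism $H_*(\mathbf{N}(\Q),\cS\otimes V)\simeq\cS_{\mathbf{N}}\otimes H_*(\mathbf{N}_p,V)$. Consequently $H_*(\bP'(\Q),\cS\otimes V)=H_*(\bP'(\Q),\cS_{\mathbf{N}}\otimes V)$ carries an action of the spherical Hecke algebra of the Levi quotient, functorial in $V$.}

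\emph{Proof.} A lattice $\Gamma\subset\mathbf{N}(\Q)$ is finitely generated and nilpotent, and its closure $N_0$ is its pro-$p$ completion. So $H_*(\Gamma,V)=\mathrm{Tor}^{\Z_p[[N_0]]}_*(\Z_p,V)$. By strong approximation, $\mathbf{N}(\Q)$ and $\mathbf{N}(\mathbf{A}_f^p)$ have the same orbits on the basis of $\cS$. Both $\mathbf{N}(\Q)$ and each stabilizer in it are unions of lattices whose closures exhaust $\mathbf{N}(\Q_p)$. Apply Shapiro's lemma, and then Hochschild--Serre. $\square$

\subsection{The boundary}

Fix $x=(\rho,\delta)\in\sx$ with $\rho$ irreducible.

\textbf{Lemma 5.2.1.} \emph{If $\bP'\neq\bP$ is a proper standard parabolic subgroup of $\tG$, then $\cH_*(\bP',\delta_J)_{x_J}=0$.}

\emph{Proof.} The Levi quotient is a product of groups $\mathbf{L}_i$ of the kinds in (G2), one of which is $\mathrm{GL}_m$ with $m<n$. Suppose the space is nonzero. By Lemma 5.1.2 it contains a simultaneous eigenvector for the Hecke algebras of the $\mathbf{L}_i$, with eigenpackets $\phi_i$. We claim that each $\phi_i$ is approximable.

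Represent the eigenvector by a cycle with coefficients in the unit ball $A^\circ$ of some $\mathbf{A}_\lambda^s$. Modulo $p^k$, its coefficients lie in a finite $I$-submodule $V\subset A^\circ/p^k$. If an integral Hecke operator $\mathsf{t}$ kills $H_*(\bP',V)$, it sends our class into $p^kH_*(\bP',A^\circ)$. The slope projector is bounded, so $v_p(\phi_i(\mathsf{t}))\geq k-O(1)$.

By Lemma 5.1.2, $H_*(\bP',V)$ is the abutment of a spectral sequence of bounded size, whose terms are homology groups of the Levi quotient with finite coefficients. Pass to a product level which trivializes these coefficients, and use the Hochschild--Serre and K\"unneth spectral sequences. We find finitely many torsion cohomology groups of $\mathbf{L}_i$ such that a power of their annihilator kills $H_*(\bP',V)$, with exponent independent of $k$. This proves the claim.

By (G2) and the Satake map, $\rho\oplus\rho^*$ has a summand of dimension $m<n$. This contradicts the irreducibility of $\rho$. $\square$

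For a character of $(F\otimes\Q_p)^\times$, let $\wt$ denote its derivative at $1$ along $\Q_p^\times$. For a parameter $\delta'$ of $\G$, put $\wt(\delta')=\wt(\prod_j\delta'_j)$. The action of the center shows that
\begin{equation}\label{center}
\wt(\delta')=\wt(\det\rho')\quad\text{whenever $\rho'$ occurs in $\cH_*(\G,\delta')$.}
\end{equation}
Put $x^*=(\rho^*,\delta^*)$, where $\delta^*=(\delta_J)^{J^c}$. This does not depend on $J$, and $\wt(\delta^*)=\wt(\det\rho^*)$. Call $x$ \emph{separated} if, for all shuffles $J$ and $J'$,
\[
\wt((\delta_J)^{J'})-\wt(\delta)\notin\Z\ \text{ unless }J'=J,\qquad
\wt((\delta_J)^{J'})-\wt(\delta^*)\notin\Z\ \text{ unless }J'=J^c.
\]

\textbf{Proposition 5.2.2.} \emph{If $x$ is separated, then}
\[
\cH_i(\bP,\delta_J)_{x_J}\simeq\bigoplus_{K'}\Bigl(\cH_{i-\ell(J)}(\G,\delta)_x\oplus\cH_{i-\ell(J^c)}(\G,\delta^*)_{x^*}\Bigr).
\]
\emph{The sum is over the finitely many tame levels $K'$ occurring in $\cS_{\mathbf{U}}$, one of which lies in $K^p$.}

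\emph{Proof.} Write $M=\G(\Q_p)$, $U=\mathbf{U}(\Q_p)$ and $P=MU$. Let $B_M$ be the Borel subgroup of $M$, and let $\xi$ be the character with parameter $\delta_J$. By Lemma 5.1.1 we must compute $H_*(\bP(\Q),\cS\otimes\Pi(\delta_J))$.

\emph{Step One: the Bruhat filtration.} The $P$-orbits $O_w$ on the flag variety are indexed by the permutations $w$ with $wBw^{-1}\cap M=B_M$. Such a $w$ corresponds to the shuffle $J'$ with $J'_v=\{2n+1-w_v^{-1}(j):j>n\}$. Write $U=U^+\times U^-$, where $U^+=U\cap wNw^{-1}$ and $U^-$ is the product of the remaining root groups. Then $\dim U^-=\ell(J')$.

The orbits give a finite $P$-stable filtration of $\Pi(\delta_J)$. Its graded piece $\Pi_w$ consists of the compactly supported germs of sections along $O_w$. Let $\Pi_w^j$ be the germs vanishing to order at least $j$ on $O_w$. The conormal space of $O_w$ at $w$ is $\fu^+=\mathrm{Lie}(U^+)\otimes_{\Q_p}L$. So $\Pi_w^j/\Pi_w^{j+1}$ is the compactly supported locally analytic induction of $\widehat\xi^w\otimes\mathrm{Sym}^j\fu^+$ from $B_MU^+$ to $P$. Here $\xi^w(t)=\xi(w^{-1}tw)$.

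For all these modules, $H_*(\mathbf{U}_p,V)=H_*(\fu,V)_U$. Indeed, the distribution algebra of a lattice $U_0\simeq\Z_p^d$ acts on $V$, and it is the ring of functions on an open polydisc. A basis of $\fu$ is a regular sequence in this ring, whose zero scheme is reduced and discrete and contains the origin. So $\mathrm{Tor}_*^{\Z_p[[U_0]]}(\Z_p,V)$ is the summand of $H_*(\fu,V)$ at the origin.

By the Poincar\'e lemma, the compactly supported locally analytic functions on $U^-$ have $\fu^-$-homology only in top degree. There it is $\det\fu^-\otimes C_c^\infty(U^-)$. The $U^-$-coinvariants of this space form a line, on which $T$ acts by $\epsilon_w=\prod_{\alpha}\epsilon\circ\alpha$, the product being over the roots of $U^-$. Induction in stages gives
\begin{equation}\label{jets}
H_{\ell(J')+k}(\mathbf{U}_p,\Pi_w^j/\Pi_w^{j+1})=\Ind_{B_M}^M\bigl(\widehat\xi^w\epsilon_w\otimes\mathrm{Sym}^j\fu^+\otimes\wedge^k\fu^+\bigr).
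\end{equation}
The $i$th coordinate of $\xi^w\epsilon_w$ is $\xi_{w^{-1}(i)}\epsilon^{w^{-1}(i)-i}$. Hence its parameter for $\G$ is $(\delta_J)^{J'}$.

\emph{Step Two: germs of high order do not contribute.} Choose $a>0$ such that the scalar $\zeta=p^{-a}\in\G(\Q)$ lies in every $K'$. It acts trivially on $\cS_{\mathbf{U}}$, and by $p^{2a}$ on $\fu$. We claim that $\zeta-1$ is bijective on $H_*(\mathbf{U}_p,\Pi_w^j)$ for large $j$. A central element acts trivially on group homology. So the claim and Lemma 5.1.2 give $H_*(\bP(\Q),\cS\otimes\Pi_w^j)=0$.

The projection $O_w\to M/B_M$ is invariant under $U$ and $\zeta$. We may therefore check the claim over a small compact open subset $\Omega\subset M/B_M$. After translating by $M$, we may assume that $\Omega$ lies in the big cell. A neighborhood of its preimage then has coordinates $U^-\times\Omega\times\overline{U^+}$, where $\overline{U^+}$ is opposite to $U^+$. The orbit is cut out by the last coordinate, and $U^-$ acts by translation on the first.

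By the Poincar\'e lemma again, the homology in question is, up to a shift and a fixed twist, $H_*(\fu^+,\mathcal{G}^j)_{U^+}$. Here $\mathcal{G}^j$ consists of the germs along $\Omega$ of $\widehat\xi^w$-valued locally analytic functions on $\Omega\times\overline{U^+}$ which vanish to order at least $j$.

An element $\partial\in\mathrm{Lie}(U^+)$ acts on $\mathcal{G}^j$ by a first order differential operator with polynomial coefficients. By homogeneity under the center of $M$, it raises the degree in the $\overline{U^+}$-variables by exactly one. Fix a radius of analyticity in $\Omega$ and shrink the radius in $\overline{U^+}$. The operator norm of $\partial$ then tends to zero. So on every germ, $\exp(\partial)-1=\partial\sum_{k\geq0}\partial^k/(k+1)!$. Since $\partial$ acts trivially on $H_*(\fu^+,\mathcal{G}^j)$, so does $U^+$.

It remains to consider the terms $\wedge^k\fu^+\otimes\mathcal{G}^j$ of the Koszul complex. On the part of degree $i\geq j$, the element $\zeta$ acts by $p^{2a(i+k)}(\widehat\xi^w\epsilon_w)(\zeta)$. The last factor is a fixed scalar times a locally unipotent operator. For large $j$, the series $\sum_{m\geq0}\zeta^m$ therefore converges on every germ, and inverts $1-\zeta$. This proves the claim.

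\emph{Step Three: localization.} By Step Two, only finitely many of the modules (\ref{jets}) matter. Each is filtered by modules $\Pi(\delta')$ for $\G$ with
\[
\wt(\delta')=\wt((\delta_J)^{J'})-2(j+k).
\]
By Lemma 5.1.1, these have finite-dimensional homology. Decompose everything under the Hecke algebra of $\G$, using Lemma 5.1.2.

By (G3), an eigenpacket which lies over $x_J$ has a Galois representation $\rho'$ with $\rho'\oplus\rho'^*\simeq\rho\oplus\rho^*$. So $\rho'$ is $\rho$ or $\rho^*$, and these are distinct because $x$ is separated. By (\ref{center}) and separatedness, $\rho$ can occur only for $J'=J$ and $j=k=0$. Likewise $\rho^*$ can occur only for $J'=J^c$ and $j=k=0$. In each case exactly one term survives. The shift $r$ of Lemma 5.1.1 is the same for $\G$ and $\tG$, so the proposition follows. $\square$

\subsection{Partial Euler characteristics}

For a tame level $K'$, put
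\[
\tau_j(x)=\sum_{i\geq j}(-1)^{i-j}\dim\cH_i(\G,\delta)_x.
\]

\textbf{Lemma 5.3.1.} \emph{If $\rho$ is irreducible, then $\tau_j(x)\geq0$ for all $j$. If $x$ occurs at level $K'$, then $\tau_j(x)>0$ for some multiple $j$ of $b$ in $[0,d]$.}

\emph{Proof.} We may assume that $x$ occurs. We first show, as in \cite[\S4.4]{Han}, that no component through $x$ has dimension $\dim\sw$. After twisting by a character of $G_F$ unramified outside $p$, we may assume that $w(x)$ lies in a space $\sw'$ as in Lemma 2.1.1. A component of full dimension would give a component of $w^{-1}(\sw')$ through $x$ of dimension $\dim\sw'$.

By (G3) and Lemma 2.1.1, this component would contain a classical point with irreducible Galois representation for which $\lambda_{\tau,i}+\lambda_{\tau c,n+1-i}$ depends on $i$. The point is cuspidal by (G1). This contradicts Clozel's purity lemma \cite[Lemme 4.9]{Clo}.

So $H^*(Y,\scd_\Omega)_x$ is torsion over weight space. Choose a smooth curve $C$ through $w(x)$ which is not contained in its support. Then $H^i(Y,\scd_C)_x$ has finite length over a discrete valuation ring. Let $\gamma_i$ be its minimal number of generators. The Tor spectral sequence \cite[Theorem 3.3.1, Remark 3.3.2]{Han} gives
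\[
\dim H^i(Y,\scd_{w(x)})_x=\gamma_i+\gamma_{i+1}.
\]

The cohomology of the fibers of $X\to Y$ is generated by classes pulled back along the determinant. Cup product with these classes commutes with the Hecke operators. By the Leray--Hirsch theorem, we get $\tau_j(x)=\sum_k\binom{b-1}{k}\gamma_{j-k}$. This is nonnegative, and it is positive for $b$ consecutive values of $j$. These values lie in $[0,d-1]$, since $\dim X=d-1$. $\square$

Call $x$ \emph{generic} if there is a prime $l\notin S$, split completely in $F$, such that for every $v\mid l$ no two eigenvalues of $(\rho\oplus\rho^*)(\mathrm{Frob}_v)$ have ratio $l$.

\textbf{Lemma 5.3.2.} \emph{Let $x$ be generic, and let $\lambda$ be the weight of $x_J$. Then $H^i(\widetilde Y,\scd_\lambda)_{x_J}=0$ for $i<d$, and $H^i_c(\widetilde Y,\scd_\lambda)_{x_J}=0$ for $i>d$.}

\emph{Proof.} Let $\Delta$ be the Hecke operator at $l$ with Satake transform $\prod_{v}\prod_{i\neq j}(X_{v,i}X_{v,j}^{-1}-l)$. By \cite[\S2.2]{AHTW}, there are positive integers $m$ and $k$, depending only on $n$, $F$ and $l$, such that $m\Delta^k$ kills $H^i(-,\Z/p^r)$ for $i<d$ and $H^i_c(-,\Z/p^r)$ for $i>d$. This holds for all $r$ and all neat product levels which are hyperspecial at $l$. It is stated there for the similitude group. Our spaces are open and closed in its Shimura varieties, compatibly with $\Delta$ \cite[\S2.1]{CS}.

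By Hochschild--Serre, a fixed power of $m\Delta^k$ kills $H^i(\widetilde Y,V)$ for $i<d$ and every finite $\Z_p[I]$-module $V$. Poincar\'e duality, which preserves $\Delta$, gives the statement for $H_c^i$. The dual of the unit ball of $\mathbf{A}^s_\lambda$ is an inverse limit of such modules $V$, so the same annihilation holds for it. Finally $\Delta$ is nonzero at $x_J$. $\square$

\textbf{Proposition 5.3.3.} \emph{Suppose $\rho$ is irreducible and $x$ is separated and generic. Then for some shuffle $J$, the eigenpacket $x_J$ lies on the core of $\sx_{\tG,\widetilde K^p}$.}

\emph{Proof.} The point $x$ occurs at one of the levels of Proposition 5.2.2. Choose $j$ for that level as in Lemma 5.3.1, and choose $J$ with $\ell(J)=d-j$. Let $h^i$ and $h^i_\partial$ be the dimensions of the overconvergent cohomology of $\widetilde Y$ and of its boundary, localized at $x_J$.

By Lemma 5.2.1 and the Mayer--Vietoris spectral sequence of the boundary, $h_\partial^i=\dim\cH_i(\bP,\delta_J)_{x_J}$. By Lemma 5.3.2 and the long exact sequence of the boundary, we have $h^i=0$ for $i<d$, $h^d\geq h^d_\partial$, and $h^i=h^i_\partial$ for $i>d$. Proposition 5.2.2 now gives
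\[
\sum_i(-1)^{i-d}h^i\geq\sum_{i\geq d}(-1)^{i-d}h_\partial^i=\sum_{K'}\bigl(\tau_j(x)+\tau_{d-j}(x^*)\bigr)>0.
\]
The last inequality is Lemma 5.3.1, applied to both $x$ and $x^*$.

By the Tor spectral sequence, the left side is, up to sign, the alternating sum of the ranks of the completed modules $H^i(\widetilde Y,\scd_\Omega)_{x_J}$ over the completed local ring of weight space. One of these modules is therefore not torsion. So a component of full dimension passes through $x_J$. $\square$

\subsection{Proof of Theorem 1.1.2}

For $s\in\Z_p$, let $x(s)\in\sx$ be the twist of $x$ by $\langle\epsilon\rangle^s$.

\textbf{Lemma 5.4.1.} \emph{If $\rho$ is irreducible, then $x(s)$ is separated and generic for all but countably many $s$.}

\emph{Proof.} Twisting adds
\[
s\sum_{v\in\Sigma}[F_v:\Q_p]\,(4|J_v\cap J_v'|-2n)
\]
to $\wt((\delta_J)^{J'})$. The coefficient of $s$ equals $2nb$ only for $J'=J$, and $-2nb$ only for $J'=J^c$. This proves separatedness.

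Let $\mathcal{M}$ be the Zariski closure of the image of $\rho\oplus\epsilon$. Its identity component $\mathcal{M}^0$ is reductive, and has a central cocharacter on which $\epsilon$ is nontrivial. Multiplying its conjugates under $\mathcal{M}/\mathcal{M}^0$, we may assume this cocharacter is central in $\mathcal{M}$. By Schur's lemma it acts on $\rho$ by scalars. Hence $\det(\mathrm{ad}\,\rho-\epsilon)$ is not identically zero on $\mathcal{M}^0$.

Let $F'$ be the Galois closure of $F$. Consider the finitely many $G_\Q$-conjugates of this function on $G_{F'}$. None vanishes identically on the identity component of the joint Zariski closure, so their product does not vanish identically. By Chebotarev's theorem there is a completely split prime $l\notin S$ such that no $\rho(\mathrm{Frob}_v)$ with $v\mid l$ has two eigenvalues of ratio $l$. The same then holds for $\rho^*$.

These ratios are unchanged by twisting. The ratio of an eigenvalue of $\rho$ to one of $\rho^*$ is multiplied by $\langle l\rangle^{-2s}$, so it equals $l^{\pm1}$ for only finitely many $s$. $\square$

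Now let $Z$ be an irreducible component of $\sx^{\mathrm{red}}$ containing a point with irreducible Galois representation. By (G3), there is a countable Zariski-dense set of such points in $Z$. Choose one $s\in\Z_p$ which satisfies Lemma 5.4.1 for all of them. There are finitely many shuffles. So by Proposition 5.3.3 there is a single $J$ such that $x(s)_J$ lies on the unitary core for a Zariski-dense set of $x\in Z$.

The Galois pseudocharacter and the parameter $\tilde\delta$ of $x(s)_J$ are analytic functions of $x\in Z$. By Proposition 4.2.1, every character $\tilde\delta_{v,1}\cdots\tilde\delta_{v,i}$ is a period on $Z$. Up to inversion and constant characters, the $\tilde\delta_{v,i}$ are the $\delta_{v,j}$ and $\delta_{v^c,j}$. Hence the values of these periods, together with constants, generate a group containing $\phi(U_t)$. By Proposition 4.1.1, $Z$ is proper.

Finally, $\B^*$ is reduced and irreducible. So a morphism from $\B^*$ to the union of the components $Z$ factors through one of them. $\square$

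\end{document}
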